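\documentclass[12pt, reqno, oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bM}{\overline{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\fr}[1]{\langle #1\rangle}
\title{The ample cone of the moduli space of curves is not polyhedral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\pagestyle{plain}

\begin{abstract}
We prove that, over the complex numbers, the nef cone of $\bM_{g,n}$ is not polyhedral for all but finitely many $(g,n)$. In particular, the cones of curves of $\bM_g$ and $\bM_{0,n}$ have infinitely many extremal rays for large $g$ and large $n$. We start from Alexeev's theorem that the F-conjecture is false. If all the cones in genus zero were polyhedral, it would provide an extremal curve which is not an F-curve. We glue copies of this curve along quadruples of marked points, and obtain a face of a larger cone of curves which detects infinitely many conic bundles on a rational elliptic surface. To pass to higher genus, we show that every nef divisor on $\bM_{0,n}$ extends to a symmetric nef divisor on $\bM_{0,N}$ for all large $N$.
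\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem about the moduli space $\bM_{g,n}$ of stable pointed curves is to describe its ample divisors, or dually its closed cone of curves $\NE(\bM_{g,n})$. The one-dimensional boundary strata, known as F-curves, give finitely many effective classes. The F-conjecture of Faber and Fulton, formulated in general by Gibney, Keel, and Morrison~\cite{GKM}, predicted that they generate this cone. It was proved for $\bM_{0,n}$ with $n\le 7$ by Keel and McKernan~\cite{KM}, and with $n=8$ by Fedorchuk and Mellit~\cite{FM}. Recently, Alexeev disproved it in positive characteristic~\cite{Ale2} and in characteristic zero:

\begin{theorem}[{\cite[Corollary~1.2]{Ale}}]\label{thm:alexeev}
In characteristic zero, $\NE(\bM_{0,n})$ is not generated by F-curves for any sufficiently large $n$.
\end{theorem}

This leaves open the finiteness statement behind the conjecture: can ampleness be tested on \emph{some} finite list of classes? The pseudo-effective cone of divisors on $\bM_{0,n}$ is known to be non-polyhedral for large $n$~\cite{CLTU}, but this does not decide the question for the nef cone. To the best of our knowledge, no $\bM_{g,n}$ over $\CC$ was known to have a non-polyhedral nef cone. We show that almost all of them do:

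\begin{theorem}\label{thm:main}
(see Theorem~\ref{thm:genus0} and Section~\ref{subsec:higher}) There is an integer $N_0$ such that, over $\CC$, the cone $\Nef(\bM_{g,n})$ is not polyhedral whenever $g+n\ge N_0$. Equivalently, $\NE(\bM_{g,n})$ has infinitely many extremal rays.
\end{theorem}

Nef cones do not change under extensions of algebraically closed fields, so the same holds over any algebraically closed field of characteristic zero. The proof is by contradiction. It uses the statement of Theorem~\ref{thm:alexeev}, and we do not estimate $N_0$.

The main tool is a gluing construction. Let $B\subset\bM_{0,n}$ span an extremal ray. Consider a curve in a larger moduli space which maps onto $B$ under several forgetful maps, and write its class as a sum of extremal curves. Under each of these maps, a summand is either contracted or has image numerically proportional to $B$. If two of the maps retain a common quadruple of points with varying cross-ratio, the same alternative must occur for both. Thus non-degeneracy propagates along chains of copies of $B$. We know nothing about $B$ except that it is not an F-curve. Nevertheless, long enough chains produce an extremal curve whose marked points contain a prescribed arrangement of lines. The universal curve over it then dominates a rational elliptic surface with infinitely many sections.

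To treat $\bM_g$ we need the following, which is independent of Theorem~\ref{thm:alexeev}. It is an analog for nef cones of the reduction of the F-conjecture to its symmetric case in~\cite{FM}.

\begin{theorem}\label{thm:ext-intro}
(see Theorem~\ref{thm:extension}) For $n\ge4$ and all sufficiently large $N$, there is a clutching map $\bM_{0,n}\to\bM_{0,N}$ along which every nef divisor is the pullback of an $S_N$-invariant nef divisor.
\end{theorem}

Several ingredients come from earlier work. The use of constant cross-ratios to restrict the summands of a curve class appears in the work of Castravet and Tevelev~\cite{CT}, and as the ``quartet rule'' for lists of rational functions in~\cite{Ale}. Proposition~\ref{prop:rays} is close in spirit to the rigidity theorem of~\cite{KM}. We use Hirzebruch's inequality~\cite{Hir} in the way Kelly did in~\cite{Kel}. The existence of infinitely many exceptional curves on nine-point blow-ups of the plane goes back to Nagata~\cite{Nag}.

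\subsection{Notations and conventions}

We work over $\CC$, and all numerical classes have real coefficients. We use the following notations:

\begin{itemize}
\item $K$ is an algebraic closure of $\CC(t)$. A \emph{circle} is the image of $\PP^1(\CC)\subset\PP^1(K)$ under an element of $\PGL_2(K)$. Three distinct points lie on a unique circle, and four distinct points are concyclic if and only if their cross-ratio lies in $\CC$.
\item Lines and planes in $K$ are affine subspaces over $\CC$. Thus $x,y,z\in K$ are collinear if and only if $\infty,x,y,z$ are concyclic.
\item For a finite set $P$, we write $\bM_P=\bM_{0,P}$. For $S\subset P$, the forgetful map is $\pi_S:\bM_P\to\bM_S$. If $|S|=4$, then $F_S$ is the pullback of a point of $\bM_S\simeq\PP^1$.
\item For a surjection $\varphi:P\to X$ with $|X|\ge4$, the clutching map $j_\varphi:\bM_X\to\bM_P$ attaches a fixed tail marked by $\varphi^{-1}(x)$ at each $x$ with $|\varphi^{-1}(x)|\ge 2$.
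\item $\TT=\RR/\ZZ$, and $\fr{x}\in[0,1)$ is the fractional part of $x$.
\end{itemize}

\subsection{Overview}

In Section~\ref{sec:curves} we describe curves in $\bM_P$ by configurations in $\PP^1(K)$, and show that a polyhedral cone of curves is generated by actual curves. In Section~\ref{sec:gluing} we introduce the gluing construction and use it to produce an arrangement of lines. In Section~\ref{sec:genus0} we prove Theorem~\ref{thm:main} in genus zero. In Section~\ref{sec:sym} we prove Theorem~\ref{thm:ext-intro} and deduce the general case.

\section{Curves and configurations}\label{sec:curves}

\subsection{Divisor and curve classes}

We first recall some standard formulas, see~\cite{Keel,KM,GKM}. For a real function $f$ on the proper nonempty subsets of $P$ with $f(I)=f(I^c)$, put
\[D_f=\sum_{i\in P}f(\{i\})\psi_i-\sum_{\{I,I^c\}}f(I)\delta_I~,\]
where the second sum runs over the boundary divisors. Every divisor class has this form, and
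\begin{equation}\label{eq:pullback}
j_\varphi^*D_f=D_{f\circ\varphi^{-1}}~.
\end{equation}
In particular, the degree of $D_f$ on the F-curve of a partition $P=I_1\sqcup\dots\sqcup I_4$ is
\begin{equation}\label{eq:Fdeg}
\sum_{k=1}^4f(I_k)-\sum_{k=2}^4f(I_1\cup I_k)~.
\end{equation}
The class $\psi_i+\psi_j$ is the sum of the boundary divisors separating $i$ from $j$. Hence
\begin{equation}\label{eq:keel}
D_f=0\quad\text{if}\quad f(I)=\sum_{i\in I,\,j\notin I}c_{ij}\ \text{ with } c_{ij}=c_{ji}~.
\end{equation}

\begin{definition}
A \emph{configuration} is a finite subset $X\subset\PP^1(K)$ which is not contained in a circle. It defines a nonconstant $K$-point of $\bM_X$, whose closure is a curve $B_X$ meeting the interior. We denote its class by $[X]$, and call $X$ \emph{extremal} if $[X]$ spans an extremal ray of $\NE(\bM_X)$.
\end{definition}

Every irreducible curve meeting the interior arises in this way. Note that any two points of a configuration belong to a non-concyclic quadruple in it.

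\begin{definition}
A \emph{coloring} of a finite set $P$ is a map $\varphi:P\to\PP^1(K)$ whose image is a configuration. We call $\varphi(x)$ the color of $x$, and put $[\varphi]=j_{\varphi*}[\varphi(P)]$. A quadruple $S\subset P$ is \emph{mobile} if its colors are distinct and not concyclic.
\end{definition}

\begin{lemma}\label{lem:colorings}
\begin{enumerate}
\item The class of any curve in $\bM_P$ is a positive combination of classes of colorings.
\item $F_S\cdot[\varphi]>0$ if and only if $S$ is mobile. The divisor $\sum_SF_S$ is ample.
\item If $[\varphi]$ spans an extremal ray, then $\varphi(P)$ is extremal.
\item If $X$ is extremal, any irreducible curve with class in $\RR_{>0}[X]$ meets the interior, and is defined by a configuration with the same concyclic quadruples as $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
An irreducible curve meets the interior of the smallest closed stratum $\prod_v\bM_{X_v}$ containing it. Since $N_1(\prod_v\bM_{X_v})=\bigoplus_vN_1(\bM_{X_v})$, its class is the sum of the classes of its projections. This proves (1). It also shows that for a curve in the boundary the colorings may be taken non-injective.

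The map $\pi_S\circ j_\varphi$ is a forgetful map if $\varphi$ is injective on $S$, and is constant otherwise. This gives the first part of (2). By (1), the product of the maps $\pi_S$ contracts no curve, which gives the second part. For (3), note that $j_\varphi$ has a forgetful map as a left inverse.

In (4), the class of each coloring provided by (1) is proportional to $[X]$. By (2), its mobile quadruples are the non-concyclic quadruples of $X$. It is therefore injective, and the claim follows.
\end{proof}

\subsection{Extremal rays}

In general, an extremal ray of a polyhedral closed cone of curves need not contain the class of a curve. We show that this does not happen in genus zero.

\begin{proposition}\label{prop:rays}
If $\NE(\bM_P)$ is polyhedral, then each of its extremal rays is spanned by a curve, and hence by the class of a coloring.
\end{proposition}

\begin{proof}
We use induction on $|P|$. The cones for smaller sets are images of $\NE(\bM_P)$, so they are polyhedral. Thus the closed cone of curves of each boundary divisor $\bM_{P'}\times\bM_{P''}$ is generated by curves. We may therefore assume that the extremal ray $R$ contains no nonzero class coming from such a cone.

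Choose $D$ in the relative interior of the facet $\Nef(\bM_P)\cap R^\perp$. By Kleiman's criterion, $D$ is ample on every boundary divisor, but is not ample. By the Nakai criterion for real divisors~\cite{CP}, there is an irreducible subvariety $V$ of dimension $e\ge1$ with $D^e\cdot V=0$. If $e=1$, then $V$ spans $R$. Assume $e\ge2$, and put
\[q(u,v)=D^{e-2}\cdot u\cdot v\cdot V~.\]
For $u\in R^\perp$ and small $\epsilon$, the classes $D\pm\epsilon u$ are nef. Their mixed intersection numbers on $V$ are nonnegative, and a positive combination of them equals $D^e\cdot V$, so they all vanish. Hence $q$ vanishes on the hyperplane $R^\perp$.

If $\pi_S|_V$ is constant, then $q(F_S,-)=0$. Otherwise $F_S\cdot V$ is represented by a nonzero effective cycle in the boundary, where $D$ is ample. In that case $q(F_S,D)>0$ and $q(F_S,A)>0$, where $A=\sum_SF_S$. The second case occurs since $A$ is ample, and so $q(A,A)>0$.

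On the other hand, if $S$ and $S'$ are both in the second case, then $F_S,F_{S'}\notin R^\perp$, so $F_S-cF_{S'}\in R^\perp$ for some $c\neq0$. Since $F_S^2=F_{S'}^2=0$, we get $q(F_S,F_{S'})=0$. Thus $q(A,A)=0$, a contradiction.
\end{proof}

In Sections~\ref{sec:gluing} and~\ref{sec:genus0} we derive a contradiction from the assumption
\begin{equation}\tag{P}\label{P}
\NE(\bM_{0,n})\text{ is polyhedral for every }n.
\end{equation}

\begin{corollary}\label{cor:seed}
Under~\eqref{P}, there is an extremal configuration with at least five points.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:alexeev} and Proposition~\ref{prop:rays}, some extremal ray contains the class of a coloring $\varphi$ but no F-curve. A coloring with four colors gives an F-curve, so $\varphi$ has at least five. Now apply Lemma~\ref{lem:colorings}(3).
\end{proof}

\section{Gluing extremal configurations}\label{sec:gluing}

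Throughout this section we assume~\eqref{P}. We enlarge the configuration of Corollary~\ref{cor:seed} in several steps, keeping it extremal.

\subsection{The gluing construction}

\begin{definition}
Let $T\subset\PP^1(K)$ be a non-concyclic quadruple. A \emph{move} replaces $T$ by $\gamma T$, where $\gamma\in\PGL_2(K)$ fixes two points of $T$ and sends a third to the fourth. In a suitable coordinate, it is given by
\[\{\infty,0,x,y\}\longmapsto\{\infty,0,y,y^2/x\}~.\]
\end{definition}

\begin{proposition}\label{prop:gluing}
Let $X$ be an extremal configuration with $|X|\ge5$, and let $L\subset\PP^1(K)$ be a finite set containing $X$. There is a coloring $\varphi$ of $L$, with image contained in an extremal configuration, such that:
\begin{enumerate}
\item Every non-concyclic quadruple in $X$ is mobile. In particular, $\varphi|_X$ is injective.
\item No concyclic quadruple in $L$ is mobile.
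\item If $T\subset L$ is mobile and $T'\subset L$ is obtained from it by a move, then $T'$ is mobile.
\item Let $Z\subset X$ be concyclic, and let $\gamma\in\PGL_2(K)$ satisfy $\gamma Z\subset L$. If $\gamma Z$ has at least three colors, then all its points have distinct colors.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{copy} of $X$ is a set $\gamma\sigma(X)$ with $\gamma\in\PGL_2(K)$ and $\sigma\in\operatorname{Aut}(K/\CC)$. It defines the same curve as $X$, so it is extremal. The group $\operatorname{Aut}(K/\CC)$ is transitive on $K\setminus\CC$. Hence the maps $\gamma\sigma$ are transitive on ordered non-concyclic quadruples.

Let $L'$ be the union of $L$ and finitely many copies, to be specified below. Write $[L']$ as a positive combination of classes of colorings which span extremal rays. Since $\pi_{X*}[L']\neq0$, one of these colorings $\varphi$ has $\pi_{X*}[\varphi]\ne0$. Its image is extremal by Lemma~\ref{lem:colorings}(3). If $S$ is concyclic, then the nef class $F_S$ vanishes on $[L']$, and hence on $[\varphi]$. This proves (2).

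For a copy $X'\subset L'$, the class $\pi_{X'*}[L']$ is a positive multiple of $[X']$. By extremality, $\pi_{X'*}[\varphi]$ is a nonnegative multiple of $[X']$. This proves (1), and also shows:
\begin{equation}\label{eq:link}
\text{if one quadruple in $X'$ is mobile, all non-concyclic ones are.}
\end{equation}

For (3), choose five points of $X$ which are not all concyclic. At most one quadruple among them is concyclic, so one of the five lies in no concyclic quadruple among them. Send this point to $\infty$. We get a copy $X_1$ containing $T=\{\infty,0,x,y\}$ and a further point $e$, with $e/x,\,e/y\notin\CC$. Let $X_2$ and $X_3$ be the images of $X_1$ under $z\mapsto ye/z$ and $z\mapsto yz/x$. Then
\[X_1\cap X_2\supset\{\infty,0,y,e\},\qquad X_2\cap X_3\supset\{\infty,0,y,ye/x\},\qquad X_3\supset T'~,\]
and none of these quadruples is concyclic. We include $X_1,X_2,X_3$ in $L'$ for each move inside $L$. Three applications of~\eqref{eq:link} give (3).

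For (4), include in $L'$ a copy containing $\gamma Z\cup\{y\}$, for each $\gamma Z\subset L$ with $|Z|\ge3$ and each $y\in X$ outside its circle. Such a copy exists because $X$ is not concyclic and $\operatorname{Aut}(K/\CC)$ fixes $\PP^1(\CC)$. Suppose three points of $\gamma Z$ have distinct colors. By (1), some $y\in X$ has a color outside the circle through these colors. The resulting quadruple is mobile, so by (2) the point $y$ is outside the circle of $\gamma Z$. By~\eqref{eq:link}, $\varphi$ is injective on the corresponding copy.
\end{proof}

Note that by (2), the colors of concyclic points are concyclic. In each application below we use finitely many points, which can be listed before $\varphi$ is chosen. We always take $L$ to contain all of them.

\subsection{Concyclic points}

\begin{lemma}\label{lem:four}
Some extremal configuration contains four concyclic points.
\end{lemma}

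\begin{proof}
Assume not, and apply Proposition~\ref{prop:gluing} to the configuration $X$ of Corollary~\ref{cor:seed}. Then each circle carries at most three colors, and each quadruple with four colors is mobile. Write $x\sim y$ if $x$ and $y$ have the same color.

We first claim that if $\{\infty,0,x,y\}$ is mobile in some coordinate, then $-x\sim x$. Rescale so that $x=1$. The maps $\alpha(z)=yz$ and $\beta(z)=(z-y)/(1-y)$, and their inverses, are moves of $T=\{\infty,0,1,y\}$. If $\gamma$ is a move of $T$, then $h\gamma h^{-1}$ is a move of $hT$. By induction, $hT$ is mobile for any fixed word $h$ in $\alpha$ and $\beta$. Since $\alpha^{-1}\beta\alpha\beta^{-1}(z)=z-1$, the quadruple $\{\infty,-1,0,y-1\}$ is mobile. Thus $-1$ has neither the color of $\infty$ nor that of $0$, which proves the claim.

Next, let $\zeta$ be either primitive sixth root of unity. For a mobile $\{\infty,0,x,y\}$, we claim that
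\begin{equation}\label{eq:zeta}
\zeta x\sim x\ \Longrightarrow\ \zeta^{-1}y\sim y~.
\end{equation}
Indeed, $\{\infty,0,x^2/y,x\}$ is mobile. By the first claim, $\{\infty,0,-x^2/y,\zeta x\}$ has the same colors, so it is mobile too. A move takes it to $\{\infty,0,\zeta x,-\zeta^2y\}$, and $-\zeta^2=\zeta^{-1}$.

Fix five points of $X$, which have distinct colors. Given a pair among them, choose a coordinate in which it is $\{\infty,0\}$, and let $x,y,z$ be the other three. By~\eqref{eq:zeta}, the six conditions $\zeta^{\pm1}x\sim x$, $\zeta^{\pm1}y\sim y$, $\zeta^{\pm1}z\sim z$ are equivalent. Call the pair \emph{marked} if they hold.

Now normalize any three of the five points to be $\infty,0,1$. The point $\zeta$ has exactly one of their three colors. We have $1-\zeta=\zeta/(\zeta-1)=\zeta^{-1}$. Using the coordinates $z$, $1-z$, and $z/(z-1)$, we see that $\zeta$ has the color of one of the three points if and only if the other two form a marked pair. So each of the ten triples contains exactly one marked pair. This is impossible, since each pair lies in three triples and $3\nmid10$.
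\end{proof}

\begin{lemma}\label{lem:five}
Some extremal configuration contains five concyclic points.
\end{lemma}

\begin{proof}
Assume not. By Lemma~\ref{lem:four}, we can apply Proposition~\ref{prop:gluing} to some $X$ containing $Z=\{\infty,0,1,c\}$ with $c\in\CC\setminus\{0,1\}$. Then $L\cap\PP^1(\CC)$ has exactly four colors.

Let $p,q,x\in\PP^1(\CC)$ have distinct colors, and choose a coordinate with $p=\infty$ and $q=0$. For $u\in\{c,\,1/(1-c),\,(c-1)/c\}$, the set $\{\infty,0,x,ux\}$ is a M\"obius image of $Z$. By Proposition~\ref{prop:gluing}(4), multiplication by $u$ exchanges the two colors other than those of $p$ and $q$. The product of the three values of $u$ is $-1$. Therefore \emph{the harmonic conjugate of $x$ with respect to $\{p,q\}$ has the fourth color}.

Denote the colors of $\infty,0,1,-1$ by $\mathsf a,\mathsf b,\mathsf c,\mathsf d$. The map $z\mapsto(1+z)/(1-z)$ permutes these points cyclically and fixes $i$, so we may assume that $i$ has color $\mathsf c$. We now apply the above rule six times:
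\[\begin{array}{c|cccccc}
\{p,q\}&\{\infty,0\}&\{0,1\}&\{\infty,\frac12\}&\{\infty,1\}&\{1,-i\}&\{1,-1\}\\
x&i&\infty&i&1-i&\infty&\frac{1-i}2\\ \hline
\text{conjugate}&-i&\frac12&1-i&1+i&\frac{1-i}2&1+i\\
\text{its color}&\mathsf d&\mathsf d&\mathsf b&\mathsf d&\mathsf b&\mathsf a
\end{array}\]
The point $1+i$ receives two colors, a contradiction.
\end{proof}

\subsection{A planar configuration}

\begin{definition}
A finite set $Y\subset K$ is \emph{generated by a triangle} if it is obtained from three non-collinear points by repeatedly adjoining a point on a line through two earlier points. A \emph{quadrilateral} is a set of eight coplanar points
\[Q=\{p,p',a_1,a_2,a_3,b_1,b_2,b_3\}\subset K\]
whose collinear triples are exactly
\[\{p,a_1,b_1\},\quad\{p,a_2,b_2\},\quad\{p',a_2,b_3\},\quad\{p',a_3,b_1\}~.\]
\end{definition}

Thus $Q$ consists of the vertices $p,a_2,p',b_1$ and one further point on each side. A set generated by a triangle lies in a plane, as does any other set with the same collinear triples.

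\begin{proposition}\label{prop:quad}
There is an extremal configuration containing $\infty$ and a set $Y\subset K$, such that $Y$ is generated by a triangle and contains a quadrilateral.
\end{proposition}

\begin{proof}
Suppose $X$ is extremal and contains a concyclic set $Z$ of $m+1\geq 5$ points. Normalize so that $\{\infty,0,1\}\subset Z\subset\PP^1(\CC)$ and $t\in X$. Put $L_0=\{0,1,t\}$ and
\[L_{k+1}=\{x+z(y-x): x,y\in L_k,\ z\in Z\setminus\{\infty\}\}~.\]
Let $h=30000$, and apply Proposition~\ref{prop:gluing} to $X\cup L_{h+1}$. Normalize $\varphi$ to fix $\infty,0,1$, so that $\varphi(t)\notin\CC$. Put $G_0=L_0$. Let $G_{k+1}$ consist of $G_k$ and the points $x+z(y-x)$ as above for which $x,y\in G_k$ have distinct colors. Let $Y_k=\varphi(G_k)$. By parts (2) and (4) of the proposition and induction, $Y_k\subset K$ is generated by a triangle, and
\begin{equation}\label{eq:rich}
\text{a line through two points of $Y_k$ contains at least $m$ points of $Y_{k+1}$.}
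\end{equation}
In both cases below we take $a_2=0$ and $b_1=1$.

First assume that we can take $m=30$. Put $p=\varphi(t)$, and choose third points $a_1\in\overline{b_1p}$ and $b_2\in\overline{a_2p}$ in $Y_1$. These five points span six lines. Joining $b_1$ to a fourth point of $Y_1$ on $\overline{a_2p}$ gives a seventh line, on which we choose $p'\in Y_2$ outside the first six. Then choose $a_3\in\overline{b_1p'}$, and after it $b_3\in\overline{a_2p'}$, in $Y_3$ and outside all other lines through two earlier points. At most $21$ lines have to be avoided at each step, so this is possible by~\eqref{eq:rich}. The result is a quadrilateral.

Otherwise take $m=4$, using Lemma~\ref{lem:five}. Every line now contains fewer than $30$ points of $Y_{h+1}$. By Hirzebruch's inequality~\cite{Hir}, every finite non-collinear subset of $\PP^2(\CC)$ has a line containing exactly two or three of its points. Hence $Y_{k+1}\ne Y_k$ by~\eqref{eq:rich}, and $W=Y_h\setminus\CC$ has more than $29000$ elements.

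For $p\in W$, let $H_p\subset Y_{h+1}$ consist of $p$ and a third point on each of $\overline{b_1p}$ and $\overline{a_2p}$. The set $\{a_2,b_1\}\cup H_p$ spans six lines, which contain fewer than $180$ points of $Y_{h+1}$. A given point belongs to $H_{p'}$ for fewer than $60$ values of $p'$, since $p'$ must lie on the line joining it to $a_2$ or to $b_1$. So fewer than $10800$ of the sets $H_{p'}$ meet the six lines of $p$. Since $|W|>2\cdot10800$, there are $p,p'\in W$ such that neither of $H_p,H_{p'}$ meets the six lines of the other. Then $\{a_2,b_1\}\cup H_p\cup H_{p'}$ is a quadrilateral.
\end{proof}

\section{Non-polyhedrality in genus zero}\label{sec:genus0}

\subsection{The surface associated to a quadrilateral}

Let $Q$ be a quadrilateral. After an affine change of coordinate and an automorphism of $K$, we may assume $Q\subset\CC+\CC t$, so that $B_{Q\cup\infty}$ is the $t$-line. The points of $Q$ are sections of the Hirzebruch surface $\mathbb F_1\to\PP^1$ disjoint from the negative section $\infty$. Contracting that section, we view them as eight lines in $\PP^2$. Lines are concurrent if and only if the corresponding points of $Q$ are collinear.

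Let $\mathcal L$ be the set of maximal collinear subsets of $Q$. Any two of the sections meet once, transversally. So the universal curve $\Sigma_Q\subset\bM_{Q\cup\{\infty,*\}}$ over $B_{Q\cup\infty}$ is the blow-up of $\mathbb F_1$ at one point for each $I\in\mathcal L$. Write $E_I$ for the exceptional curves, and $H$ for the pullback of a line. For $I\subsetneq Q$ with $|I|\ge2$, we have
\begin{equation}\label{eq:restrict}
\psi_\infty|_{\Sigma_Q}=H,\qquad \delta_{I\cup*}|_{\Sigma_Q}=\begin{cases}E_I& I\in\mathcal L\\0& I\notin\mathcal L~.\end{cases}
\end{equation}
The first equality holds because $\psi_\infty=\pi_{Q\cup\infty}^*\psi_\infty+\delta_{\{\infty,*\}}$ restricts to a fiber plus the negative section.

Let $I_{kl}\in\mathcal L$ be the set containing $a_k$ and $b_l$, and write $E_{kl}=E_{I_{kl}}$. The nine corresponding points of $\PP^2$ are distinct, and are the base points of the pencil spanned by the cubics $a_1a_2a_3$ and $b_1b_2b_3$. Their blow-up $\Sigma'_Q$ is a rational elliptic surface dominated by $\Sigma_Q$. Its anticanonical class $G=3H-\sum E_{kl}$ is nef, and $G^2=0$.

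For a three-element set $\tau\subset\{1,2,3\}^2$, put $\alpha_\tau=H-\sum_{kl\in\tau}E_{kl}$. Call $\tau$ a \emph{transversal} if it is the graph of a permutation. We single out
\[\tau_1=\{11,22,33\},\qquad \tau_2=\{12,23,31\}~.\]

\begin{lemma}\label{lem:conics}
There are pairwise non-proportional classes $D_s$, $s\in\ZZ$, with coefficients independent of $Q$, such that $D_s$ is nef on $\Sigma'_Q$, $D_s^2=0$, and $D_s\cdot\alpha_\tau\ge0$ for every transversal $\tau\ne\tau_1,\tau_2$.
\end{lemma}

\begin{proof}
Let $v=\alpha_{\tau_1}-\alpha_{\tau_2}$, so that $v^2=-6$ and $v\cdot G=0$. We have $v\cdot\alpha_\tau=|\tau\cap\tau_2|-|\tau\cap\tau_1|$. This vanishes when $\tau$ is a row, a column, or a transversal other than $\tau_1,\tau_2$. The maps
\[T_s(x)=x+s(x\cdot G)v-s(x\cdot v)G+3s^2(x\cdot G)G\]
are isometries of the Picard lattice which fix $G$, with $T_s^{-1}=T_{-s}$. Let $D_0=H-E_{13}$, which is nef, and put
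\[D_s=T_sD_0=D_0+2sv+6s^2G~.\]
Then $D_s^2=0$ and $D_s\cdot G=2$. For the transversals in question, $D_s\cdot\alpha_\tau=D_0\cdot\alpha_\tau\ge0$.

By Riemann--Roch, $D_s$ is effective. So we only need to check nefness on curves $C$ of negative square, which by adjunction are $(-1)$-curves or $(-2)$-curves. In the first case $T_{-s}C$ is effective by Riemann--Roch, so $D_s\cdot C=D_0\cdot T_{-s}C\ge0$. In the second case $C$ is a proper component of a member of the pencil. Its class is then $\alpha_\tau$ or $G-\alpha_\tau$, where $\tau$ indexes three collinear base points. Such a $\tau$ is a row, a column, or a transversal. It is not $\tau_1$, since $p,a_3,b_3$ are not collinear, and it is not $\tau_2$, since $p',a_1,b_2$ are not collinear. Hence $D_s\cdot C=D_0\cdot C\ge0$.
\end{proof}

\subsection{A non-polyhedral face}

\begin{theorem}\label{thm:genus0}
The cone $\Nef(\bM_{0,n})$ is not polyhedral for any sufficiently large $n$.
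\end{theorem}

\begin{proof}
Pullback identifies $\Nef(\bM_{0,n})$ with a linear section of $\Nef(\bM_{0,n+1})$, so it suffices to refute~\eqref{P}. Assume it, and take $Q\subset Y\subset X$ as in Proposition~\ref{prop:quad}. The classes in $\NE(\bM_{X\cup*})$ whose pushforward lies in $\RR_{\ge0}[X]$ form a face. By Proposition~\ref{prop:rays}, it is generated by finitely many curves. Let $\Phi$ be its image in $N_1(\bM_{Q\cup\{\infty,*\}})$.

The cone $\Phi$ is polyhedral. It contains all curves in $\Sigma_Q$, since the universal curve over $B_X$ surjects onto $\Sigma_Q$. By Lemma~\ref{lem:colorings}(4), any curve spanning the ray of $[X]$ comes from a configuration with the same concyclic quadruples. As $Y$ is generated by a triangle, the points corresponding to $Q$ again form a quadrilateral. Thus $\Phi$ is generated by curves of two kinds:
\begin{enumerate}
\item[(a)] curves in $\Sigma_{Q'}$, for some quadrilateral $Q'$;
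\item[(b)] curves contracted by forgetting $*$.
\end{enumerate}

Consider the vector space of real functions $u$ on subsets of $Q$ which vanish on $\emptyset$, on singletons, and on the members of $\mathcal L$ other than the $I_{kl}$. Put
\[\widetilde D(u)=u(Q)\psi_\infty-\sum_{I\subsetneq Q,\ |I|\ge2}u(I)\delta_{I\cup*},\qquad D(u)=u(Q)H-\sum_{k,l}u(I_{kl})E_{kl}~.\]
By~\eqref{eq:restrict}, $\widetilde D(u)$ restricts to $D(u)$ on every $\Sigma_{Q'}$. Therefore
\[\mathcal C=\{D(u):\widetilde D(u)\ge0\text{ on }\Phi\}\]
is a polyhedral subcone of $\Nef(\Sigma'_Q)$. We claim that it contains all the classes $D_s$ of Lemma~\ref{lem:conics}. By the Hodge index theorem, a nonzero nef class of square zero on a surface spans an extremal ray of the nef cone. So the claim gives infinitely many extremal rays of $\mathcal C$, a contradiction.

Write $D_s=dH-\sum m_{kl}E_{kl}$, so that $m_{kl}\ge0$. Set $u(Q)=d$. For $I\subsetneq Q$, let $u(I)$ be the maximum of $\sum m_{kl}$ over families of pairwise disjoint sets $I_{kl}\subset I$. Then $u$ satisfies the vanishing conditions and $D(u)=D_s$, so $\widetilde D(u)$ is nonnegative on curves of kind (a).

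A curve of kind (b) degenerates to a sum of F-curves with partitions $\{*\}\sqcup I\sqcup J\sqcup J'$, where $\infty\in J'$. By~\eqref{eq:Fdeg}, the degree of $\widetilde D(u)$ on such a curve is
\[u(I\cup J)-u(I)-u(J)~.\]
This is nonnegative by construction if $I\cup J\ne Q$. It remains to show that $\sum m_{kl}\le d$ for every family of pairwise disjoint sets $I_{kl}$. Such a family has at most three members. If it has at most two, the inequality follows by intersecting $D_s$ with a line through the corresponding base points. If it has three, it is indexed by a transversal $\tau$. Since $p\in I_{11}\cap I_{22}$ and $p'\in I_{23}\cap I_{31}$, we have $\tau\ne\tau_1,\tau_2$, and the inequality is $D_s\cdot\alpha_\tau\ge0$.
\end{proof}

\section{Symmetric divisors and higher genus}\label{sec:sym}

In this section we fix $n\ge4$, and no longer assume~\eqref{P}. For large $N$, put
\[w_i=\lfloor N^{i/n}\rfloor\quad(1\le i<n),\qquad w_n=N-w_1-\dots-w_{n-1}~.\]
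Any fixed nontrivial integral linear relation among the $w_i$ fails for large $N$. In particular, the sums $w(I)=\sum_{i\in I}w_i$ are distinct. Let $j_w:\bM_{0,n}\to\bM_{0,N}$ be the clutching map of a surjection with fibers of sizes $w_i$.

\begin{theorem}\label{thm:extension}
For all sufficiently large $N$, the map
\[j_w^*:\Nef(\bM_{0,N})^{S_N}\to\Nef(\bM_{0,n})\]
is surjective.
\end{theorem}

We will take any symmetric extension of a nef divisor, and correct it by symmetric nef divisors in the kernel of $j_w^*$.

\subsection{Nef divisors from weights}

Let $\mu\in\RR^r$, $r\geq 4$, have integral sum, and assume that no proper nonempty subset of its entries does. Put
\[D_\mu=D_f,\quad f(I)=\fr{\mu(I)}(1-\fr{\mu(I)}),\qquad e(\mu)=\sum_i\fr{\mu_i}~.\]
These are the real versions of the type A, level one conformal block divisors~\cite{Fak}. The following argument is a variant of one by Fedorchuk~\cite{Fed}.

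\begin{lemma}\label{lem:weights}
The divisor $D_\mu$ on $\bM_{0,r}$ is nef. It is zero if $e(\mu)\in\{1,r-1\}$. Otherwise it is a combination of all boundary divisors with strictly positive coefficients.
\end{lemma}

\begin{proof}
Write $e=e(\mu)$. The vector $(\fr{\mu_i})$ lies in the relative interior of a hypersimplex. So there is a random $e$-element subset $T$, taking every value with positive probability, which contains $i$ with probability $\fr{\mu_i}$. Let $V(I)$ be the variance of $|T\cap I|$. Since $|T|$ is constant, $V(I)=-\sum_{i\in I,j\notin I}\operatorname{Cov}(1_{i\in T},1_{j\in T})$, so $D_V=0$ by~\eqref{eq:keel}. As $V=f$ on singletons, we get
\[D_\mu=\sum_{\{I,I^c\}}(V(I)-f(I))\delta_I~.\]
An integer random variable with mean $x$ has variance at least $\fr x(1-\fr x)$, with equality exactly when it is supported on $\{\lfloor x\rfloor,\lceil x\rceil\}$. The variable $|T\cap I|$ takes $1+\min(e,r-e,|I|,|I^c|)$ consecutive values. This proves the last two assertions.

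In particular, $D_\mu$ is nonnegative on curves meeting the interior. By~\eqref{eq:pullback}, its pullbacks along clutching maps have the same form, so it is nef by Lemma~\ref{lem:colorings}(1).
\end{proof}

\begin{definition}
For irrational $\theta$, let $\mu^\ell\in\RR^N$ have $\ell$-th entry $(1-N)\theta$ and all other entries $\theta$. Put $E_\theta=\sum_{\ell=1}^ND_{\mu^\ell}$.
\end{definition}

This is a symmetric nef divisor. If $j_u$ is a clutching map with fibers of sizes $u_1,\dots,u_r$, then~\eqref{eq:pullback} gives
\begin{equation}\label{eq:Etheta}
j_u^*E_\theta=\sum_{k=1}^ru_kD_{\nu^k},\qquad e(\nu^k)=\Big\lceil\sum_{i\ne k}\fr{u_i\theta}\Big\rceil~,
\end{equation}
where $\nu^k$ is obtained from $\theta u$ by subtracting $N\theta$ from the $k$-th entry. Let $\Theta$ be the set of irrational $\theta$ with $\sum_i\fr{w_i\theta}<1$. By Lemma~\ref{lem:weights}, $j_w^*E_\theta=0$ for $\theta\in\Theta$.

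\subsection{An arithmetic lemma}

Call $(u_1,\dots,u_r)$ a \emph{coarsening} of $w$ if $u_k=w(I_k)$ for some partition $\{1,\dots,n\}=I_1\sqcup\dots\sqcup I_r$.

\begin{lemma}\label{lem:arith}
Let $N$ be sufficiently large, and let $u_1,\dots,u_4$ be positive integers with sum $N$. Suppose that for no $\theta\in\Theta$ do three of the numbers $\fr{u_k\theta}$ have sum in $(1,2)$. Then $u$ is a coarsening of $w$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $N\to\infty$. Pass to a subsequence along which each integral linear relation among the entries of $(w,u)$ either eventually holds or eventually fails. Those which hold form a saturated lattice, and so cut out a connected torus $\mathcal H\subset\TT^{n+4}$. By Weyl's criterion, the images of Lebesgue measure under $\theta\mapsto\theta(w,u)$ converge weakly to Haar measure on $\mathcal H$.

We also write $w_i,u_k$ for the coordinate characters of $\mathcal H$. The $u_k$ are nonzero, $\sum u_k=\sum w_i$, and $w:\mathcal H\to\TT^n$ is surjective. Let $\mathcal K$ be its kernel. Put
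\[x_k=\fr{u_k},\qquad y=\sum_i\fr{w_i},\qquad U=\{w_i\ne0\text{ for all }i,\ y<1\}\subset\mathcal H~.\]
An open set which is null for all the approximating measures is disjoint from $\mathcal H$. Hence
\begin{equation}\label{eq:triple}
\text{on $U$, no three nonzero $x_k$ have sum in $(1,2)$.}
\end{equation}
Let $U'\subset U$ be defined by $\frac13<y<\frac23$, and take a point of $U'$ with all $x_k\ne0$. If $\sum x_k=1+y$, then~\eqref{eq:triple} gives $x_k\ge y$ for all $k$, contradicting $y>\frac13$. Similarly $\sum x_k=2+y$ contradicts $y<\frac23$. So the point has one of two types:
\[(+)\ \ \sum x_k=y,\qquad\qquad(-)\ \ \sum(1-x_k)=1-y~.\]
All $x_k$ are less than $y$ in the first type, and greater than $y$ in the second.

\emph{Step 1: no $u_k$ vanishes on $U'$.} Otherwise take a general point of a component of its zero locus in $U'$. All $u_l$ vanishing there are proportional. Nearby points have type $(+)$ on one side and type $(-)$ on the other. It follows that the vanishing characters are positive multiples of one another, and that the remaining $x_l$ equal $y$. By $(+)$, exactly one $x_l$ remains. So three of the characters are $av,bv,cv$, with integers $a\ge b\ge c>0$ and a character $v\ne0$.

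The set $v(U)$ is invariant under $v(\mathcal K)$, and we claim that it is dense in $\TT$. This is clear if $v(\mathcal K)$ is infinite. If $v(\mathcal K)$ has order $q$, then $qv$ is a nonzero integral linear form in the $w_i$. Its values on the open unit simplex fill an interval of length at least one, and the claim follows. Hence $v$ takes on $U$ a value strictly between $\frac1{a+b+c}$ and $\min(\frac1a,\frac2{a+b+c})$. This contradicts~\eqref{eq:triple}.

Let $\Delta=\{x\in\RR_{>0}^4:\sum x_k=\frac12\}$. By Step 1, $u$ maps the $\mathcal K$-invariant set $U\cap\{y=\frac12\}$ into the image of $\Delta\cup-\Delta$ in $\TT^4$.

\emph{Step 2: $u(\mathcal K)=0$.} A coset of $u(\mathcal K)$ lies in $\Delta\cup-\Delta$. Suppose it has two points in the same simplex. Changing sign if necessary, let this be $\Delta$. Call one of the points $x$, and let $d\in\RR^4$ be their difference. Replacing $d$ by $-d$ and renumbering, assume $d_1,d_2\ge0$. Let $m\geq1$ be least with $x+md\notin\Delta$ in $\RR^4$. Some coordinate of $x+md$ lies in $(-\frac12,0]$, so its image lies in $-\Delta$, and all its coordinates have fractional part greater than $\frac12$. But its first two coordinates are positive with sum less than one, a contradiction.

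The only remaining possibility is that $u(\mathcal K)$ has order two and exchanges the simplices, so that it is generated by $(\frac12,\frac12,\frac12,\frac12)$. Adding this to a point of $\Delta$ gives fractional parts with sum $\frac52$, whereas on $-\Delta$ the sum is $\frac72$.

\emph{Step 3.} By Step 2, $u=\sum_iw_i\mathbf a_i$ with $\mathbf a_i\in\ZZ^4$. By connectedness, the vectors $\sum\lambda_i\mathbf a_i$ with $\lambda_i>0$ and $\sum\lambda_i=\frac12$ lie in a single simplex $\mathbf m\pm\Delta$, with $\mathbf m\in\ZZ^4$. The half-integral points $\mathbf a_i/2$ of its closure are vertices. So eventually along our sequence
\[u_k=2m_kN\pm w(I_k)\]
for a partition $(I_k)$, with the same sign for all $k$. Since $0<u_k<N$, the sign is $+$ and $\mathbf m=0$. Thus $u$ is a coarsening, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Let $u=(u_1,\dots,u_r)$ be positive integers with sum $N$ and $r\ge4$. Suppose that $j_u^*E_\theta=0$ for all $\theta\in\Theta$. By~\eqref{eq:Etheta} and Lemmas~\ref{lem:weights} and~\ref{lem:arith}, every merging of $u$ into four parts is a coarsening of $w$. Any two entries of $u$ occur as parts of such a merging. Since the sums $w(I)$ are distinct, $u$ itself is a coarsening of $w$.

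There are finitely many $u$. So we can choose a finite sum $E$ of divisors $E_\theta$, $\theta\in\Theta$, such that $j_u^*E$ is a strictly positive combination of all boundary divisors whenever $u$ is not a coarsening.

Let $D_f$ be nef on $\bM_{0,n}$. For $J\subset\{1,\dots,N\}$, put $\tilde f(J)=f(I)$ if $|J|=w(I)$ for some $I$, and $\tilde f(J)=0$ otherwise. The divisor $D=D_{\tilde f}+cE$ is symmetric, and $j_w^*D=D_f$. If $u$ is a coarsening, then $j_u^*D$ is a pullback of $D_f$, so it is nef. For $c\gg0$ and all other $u$, it is an effective combination of boundary divisors. In both cases it is nonnegative on curves meeting the interior, so $D$ is nef by Lemma~\ref{lem:colorings}(1).
\end{proof}

\subsection{Higher genus}\label{subsec:higher}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Attaching a fixed curve of arithmetic genus one at each of $g$ marked points gives a map $\bM_{0,g+n}/S_g\to\bM_{g,n}$. By~\cite[Theorem~0.7]{GKM}, every rational nef class on the source is the pullback of a nef class. Suppose $\Nef(\bM_{g,n})$ is polyhedral. Its image is then closed, so it equals $\Nef(\bM_{0,g+n})^{S_g}$, which is therefore polyhedral.

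Pullback along forgetful maps identifies $\Nef(\bM_{0,n})$, for $n\ge4$, and $\Nef(\bM_{0,g})^{S_g}$, for $g\ge4$, with linear sections of this cone. The first is not polyhedral for large $n$, by Theorem~\ref{thm:genus0}. The second is not polyhedral for large $g$, by Theorems~\ref{thm:genus0} and~\ref{thm:extension}. Hence $g+n$ is bounded.
\end{proof}

\end{document}
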